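\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremZ}{Theorem Z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lie algebras and torsion groups]{Lie algebras with identity and torsion groups with probabilistic identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Burnside problem, PI Lie algebras, profinite groups, probabilistic identities, generalized Fitting height}
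\subjclass[2020]{20F50, 20E18, 20P05, 17B01}

\begin{abstract}
We prove that a finitely generated Lie algebra with a polynomial identity is finite dimensional if each commutator in the generators acts algebraically on each generator. We also prove that a finitely generated residually finite torsion group is finite if a nontrivial word takes some value with positive probability on its profinite completion. Both results extend theorems of Zelmanov. The main step is a bound for the generalized Fitting height of a finite group with a probabilistic identity, which proves a conjecture of Larsen.
\end{abstract}

\maketitle

\section{Introduction}

The problems of Burnside and Kurosh ask whether finiteness conditions on single elements force a finitely generated group or algebra to be finite or finite dimensional. Golod showed in 1964 that they do not. For Lie algebras with an identity, however, E.~Zelmanov proved the following theorem over an arbitrary field \cite[Theorem 1.1]{Z2}. Write $S\langle a_1,\dots,a_m\rangle$ for the set of all iterated commutators in $a_1,\dots,a_m$, including the $a_i$, and put $y\ad(s)=[y,s]$.

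\begin{theoremZ}
A Lie algebra with generators $a_1,\dots,a_m$ is nilpotent if it satisfies a polynomial identity and $\ad(s)$ is nilpotent for all $s\in S\langle a_1,\dots,a_m\rangle$.
\end{theoremZ}

Our first result replaces nilpotence of $\ad(s)$ by a condition that every finite dimensional algebra satisfies and that is tested only on the generators.

\begin{theorem}\label{T1}
Let $L$ be a Lie algebra over an arbitrary field, with generators $a_1,\dots,a_m$ and a polynomial identity. Suppose that for every $s\in S\langle a_1,\dots,a_m\rangle$ and every $i$ the elements $a_i\ad(s)^n$, $n\geq0$, are linearly dependent. Then $L$ is finite dimensional.
\end{theorem}

By the Engel--Jacobson theorem this contains Theorem Z. The case of zero characteristic with all operators $\ad(y)$, $y\in L$, algebraic is due to Zelmanov \cite{Z1}. Lie algebras of locally finite derivations of affine commutative algebras were recently treated by M.~A.~Belabbas \cite{Be} in zero characteristic and by O.~Bezushchak and A.~Petravchuk \cite{BP} in positive characteristic. The proof of Theorem \ref{T1} is a short reduction to Theorem Z.

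Most of the paper concerns groups. Zelmanov deduced from Theorem Z that a finitely generated residually-$p$ torsion group is finite if its pro-$p$ completion satisfies a pro-$p$ identity \cite[Theorem 1.3]{Z2}. We require the identity to hold only with positive probability, and for ordinary words we allow all residually finite groups.

Let $\Fr_k$ be the free group of rank $k$. For a finite or profinite group $G$ we denote by $x=(x_1,\dots,x_k)$ a Haar random element of $G^k$. A word $w\neq1$ is a \underline{probabilistic identity} of $G$ if $\PP(w(x)=g)>0$ for some $g\in G$.

\begin{theorem}\label{T2}
Let $G$ be a profinite group with a dense finitely generated torsion subgroup. Suppose that $G$ has a probabilistic identity $w\neq 1$, where either
\begin{enumerate}
\item[(a)] $w\in\Fr_k$, or
\item[(b)] $G$ is a pro-$p$ group and $w$ lies in the free pro-$p$ group of rank $k$.
\end{enumerate}
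Then $G$ is finite.
\end{theorem}

Since $\Fr_k$ is countable, we obtain the following.

\begin{corollary}\label{C}
Let $\Gamma$ be an infinite finitely generated residually finite torsion group. Then, for every $k$, almost every $k$-tuple in its profinite completion freely generates a free group.
\end{corollary}

M.~Larsen and A.~Shalev \cite{LS1} asked whether a finitely generated residually finite group with a probabilistic identity satisfies an identity; see \cite{KOTVW} for the state of the pro-$p$ case. Theorem \ref{T2} answers this for torsion groups. The conclusion of Corollary \ref{C} was known for weakly branch groups, such as the Grigorchuk and Gupta--Sidki groups (M.~Ab\'ert \cite{Ab}), and for groups with unbounded nonabelian upper composition factors \cite{LS2}.

The passage from pro-$p$ groups to profinite groups rests on a theorem about finite groups.

\begin{theorem}\label{T3}
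Let $1\neq w\in\Fr_k$ and $\eps>0$. If $G$ is a finite group and $\PP(w(x)=g)\geq\eps$ for some $g\in G$, then the generalized Fitting height of $G$ is bounded in terms of $w$ and $\eps$.
\end{theorem}

In particular, the nonsolvable length of $G$ is bounded. This was conjectured by Larsen, and proved for certain words by A.~Bors and Shalev \cite{BS}. For laws ($\eps=1$), F.~Fumagalli, F.~Leinen and O.~Puglisi \cite{FLP} bounded the nonsolvable length, and a preprint of Leinen and Puglisi \cite{LP} bounds the Fitting height of solvable groups. Together with \cite{Z2}, these results give the case of Theorem \ref{T2}(a) in which $w$ is a law. We do not use them. Their bounds are linear in the length of $w$, whereas ours is not explicit.

The classification of finite simple groups enters only through one theorem of \cite{LS2}, stated in Section \ref{S6}. All actions are on the right, and $a^g=g^{-1}ag$.

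\section{Algebraic commutators}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F$ be the ground field. After linearization, $L$ satisfies a nonzero identity
\[f=\sum_{\sigma\in S_d}\alpha_\sigma[y_0,y_{\sigma(1)},\dots,y_{\sigma(d)}].\]
For a formal commutator $c$ in letters $x_1,\dots,x_m$, let $s$ be its value at $a_1,\dots,a_m$. Choose $n=n(c,i)$ such that $a_i\ad(s)^n$ lies in the span of the $a_i\ad(s)^j$, $j<n$.

Let $O$ be a commutative ring in which the coefficients $\alpha_\sigma$ are defined. Let $M(O)$ be the Lie $O$-algebra with generators $x_1,\dots,x_m$ and relations
\[f(c_0,\dots,c_d)=0,\qquad x_i\ad(c)^{n(c,i)}=0,\]
where $c,c_0,\dots,c_d$ run over all formal commutators. This algebra is graded by length, its components are finitely generated $O$-modules, and its formation commutes with change of scalars.

If $O$ is a field of characteristic $p>0$, then $\ad(c)^{p^e}$ is a derivation of $M(O)$. For large $e$ it kills the generators, so it is zero. Thus $M(O)$ is nilpotent by Theorem Z, provided that $f\neq0$ over $O$.

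If $F$ has characteristic zero, extend the $2$-adic valuation of $\mathbb Q$ to $F$. Let $O$ be the valuation ring and $\bar O$ its residue field. Scale $f$ so that all $\alpha_\sigma$ lie in $O$ and one of them is $1$. For large $N$ we have $M(O)_N\otimes\bar O=M(\bar O)_N=0$. By Nakayama's lemma $M(O)_N=0$, whence $M(F)_N=0$. So $M(F)$ is finite dimensional in every characteristic.

Let $L_{(j)}$ be the span of the commutators of length $\leq j$ in the $a_i$. The Lie algebra $\bigoplus_j L_{(j)}/L_{(j-1)}$ is generated by the classes of the $a_i$, and these satisfy the relations of $M(F)$. Hence $\dim L\leq\dim M(F)<\infty$.
\end{proof}

\section{The case of virtually pro-$p$ groups}

The first lemma is a case of a theorem of Bahturin, Sehgal and Zaicev \cite{BSZ}. We include a proof, based on a counting argument of Razmyslov \cite{R}.

\begin{lemma}\label{Laut}
Let a finite group $\Phi$ act on a Lie algebra $L$ by automorphisms. Suppose that, identically on $L$, the commutator $[y_0,y_1,\dots,y_n]$ equals a fixed linear combination of commutators
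\[[y_0,y_{\sigma(1)}^{\gamma_1},\dots,y_{\sigma(n)}^{\gamma_n}],\qquad 1\neq\sigma\in S_n,\quad\gamma_i\in\Phi.\]
Then $L$ satisfies a polynomial identity.
\end{lemma}

\begin{proof}
Regard the products $\ad(y_{i_1}^{\gamma_1})\cdots\ad(y_{i_N}^{\gamma_N})$ as multilinear maps $L^N\to\End L$. Here the \emph{pattern} $i_1\dots i_N$ is a permutation of $1,\dots,N$. Call a pattern reducible if it contains $n$ consecutive segments, each beginning with its largest entry, whose first entries decrease.

Let $c_j$ be the left-normed commutator of the variables in the $j$th segment. Modulo lexicographically smaller patterns, the product over this segment equals $\ad(c_j)$. Applying the hypothesis to $\ad(c_1)\cdots\ad(c_n)$, we express a product with reducible pattern through products with smaller patterns. So all the products span a space of dimension $\leq|\Phi|^Nb_N$, where $b_N$ is the number of irreducible patterns.

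Cut a pattern before each left-to-right maximum. Make the first entry of each piece the root of a tree, and obtain its branches recursively from the rest of the piece. This encodes the pattern injectively by a rooted forest whose labels decrease away from the roots. A descending path with $n$ vertices makes the pattern reducible: start a segment at each of its vertices, and let the last segment have length one.

The exponential generating functions $e_j$ of such forests with at most $j$ levels satisfy $e_0=1$ and $e_{j+1}(t)=\exp\int_0^te_j$. They are entire, so $|\Phi|^Nb_N<N!$ for large $N$. The $N!$ products without automorphisms are then linearly dependent.
\end{proof}

Let $P$ be a finitely generated pro-$p$ group, $A=\Fp[[P]]$, and $\mathfrak m$ the augmentation ideal of $A$. The subgroups $P_i=\{a\in P\mid a-1\in\mathfrak m^i\}$ form a base of neighborhoods of $1$. For $a\in P_i$ let $\bar a$ be the class of $a-1$ in $\mathfrak m^i/\mathfrak m^{i+1}$. These classes span a Lie subalgebra $L(P)\cong\bigoplus P_i/P_{i+1}$ of $\gr A$.

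Write $\Ad(a)$ for conjugation by $a$ on $A$, and put $D(a)=\Ad(a)-1$. If $a\in P_i$, then $D(a^{\pm1})$ raises the filtration by $i$ and induces $\pm\ad(\bar a)$ on $\gr A$.

J.~S.~Wilson and Zelmanov \cite{WZ} obtained identities of $L(P)$ by linearizing coset identities. We combine linearization with Steinhaus' observation that a set of positive measure almost coincides with its small translates.

\begin{proposition}\label{Ppi}
Let $P$ be a finitely generated open normal pro-$p$ subgroup of a profinite group $G$. Suppose that $G$ has a probabilistic identity $w\ne1$, where either $w\in\Fr_k$, or $G=P$ and $w$ is a pro-$p$ word. Then $L(P)$ satisfies a polynomial identity.
\end{proposition}

\begin{proof}
There is a closed set $\mathcal X\subseteq G^k$ of positive Haar measure $\mu(\mathcal X)$ that lies in one coset of $P^k$ and on which $w$ is constant.

Below we choose, depending only on $w$, an integer $n\geq1$, a partition $\{1,\dots,n\}=J_1\cup\dots\cup J_k$ (empty parts are allowed), and an ordering of each $J_j$. Given $a_1,\dots,a_n\in P$ and $I\subseteq\{1,\dots,n\}$, let $t_I\in P^k$ have as $j$th entry the ordered product of the $a_l$, $l\in I\cap J_j$.

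Choose $d$ with $\mu((P_d)^k\mathcal X\setminus\mathcal X)<2^{-n}\mu(\mathcal X)$. Let $a_l\in P_{d_l}$ with $d_l\geq d$. For each $I$, the set of $x\in\mathcal X$ with $t_Ix\notin\mathcal X$ has measure less than $2^{-n}\mu(\mathcal X)$. Hence some $x\in\mathcal X$ has $t_Ix\in\mathcal X$ for all $I$, and then
\begin{equation}\label{alt}
\sum_I(-1)^{n-|I|}\Ad(w(t_Ix))=0.
\end{equation}
Expand this using $\Ad(a_l^{\pm1})=1+D(a_l^{\pm1})$. Terms that omit some index $l$ cancel. Among the remaining terms, those with a repeated index raise the filtration by more than $\sum d_l$. We compute the operator of degree $\sum d_l$ induced on $\gr A$.

\underline{Case 1.} Let $G=P$. Let $w_n$ be the lowest nonzero homogeneous component of $w-1$ under the Magnus embedding $x_j\mapsto1+X_j$ into $\Fp\langle\langle X_1,\dots,X_k\rangle\rangle$, and let $n$ be its degree. Fix a monomial of $w_n$, and take $|J_j|$ to be its degree in $X_j$. The orderings are arbitrary.

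Each $D(x_j)$ raises the filtration, so terms containing it do not contribute. Thus \eqref{alt} says that the multilinear part of
\[w_n\Big(\sum_{l\in J_1}\ad(\bar a_l),\dots,\sum_{l\in J_k}\ad(\bar a_l)\Big)\]
vanishes. This part is a nonzero polynomial, since each of its monomials arises from exactly one monomial in the $X_j$. So $L_{\geq d}=\bigoplus_{i\geq d}P_i/P_{i+1}$ satisfies a polynomial identity.

\underline{Case 2.} Let $w\in\Fr_k$ be reduced of length $n$, and let $J_j$ be the set of positions of the letters $x_j^{\pm1}$. Order $J_j$ so that the positions within each maximal syllable $x_j^e$ come in decreasing order if $e>0$ and in increasing order if $e<0$.

A contributing term is specified by a map $\pi$ of $\{1,\dots,n\}$ to itself that preserves each $J_j$: the factor $D(a_l^{\pm1})$ is taken from the letter in position $\pi(l)$. Move the operators $\Ad(x_j^{\pm1})$ to the right and cancel their product $\Ad(w(x))$. Since $P$ acts trivially on $\gr A$, the term becomes
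\[\pm\ad(\bar a_{\sigma(1)}^{\gamma_1})\cdots\ad(\bar a_{\sigma(n)}^{\gamma_n}),\qquad\gamma_i\in G/P.\]
The sign, $\sigma$ and the $\gamma_i$ depend only on $\pi$ and on the coset containing $\mathcal X$.

Suppose that $\sigma=1$. Then $\pi$ is nondecreasing. Adjacent syllables involve different variables, so the syllable containing $\pi(l)$ advances whenever the syllable containing $l$ does. Hence $\pi$ maps each syllable into itself. By our choice of orderings, $\pi$ is strictly increasing on each syllable. So $\pi$ is the identity map, and exactly one term has $\sigma=1$.

After replacing each variable by a suitable image under $G/P$, we obtain an identity on $L_{\geq d}$ as in Lemma \ref{Laut}. So $L_{\geq d}$ again satisfies a polynomial identity.

In both cases, substituting commutators of length $d$ in disjoint sets of variables gives a nonzero identity of $L(P)$.
\end{proof}

\begin{corollary}\label{Cp}
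Theorem \ref{T2} holds if $G$ has an open normal pro-$p$ subgroup $P$.
\end{corollary}

\begin{proof}
In case (b) take $P=G$. Let $\Gamma$ be the dense torsion subgroup. Then $\Gamma\cap P$ is finitely generated and dense in $P$. Every homogeneous element of $L(P)$ has the form $\bar a$ with $a\in\Gamma\cap P$. If $a^{p^e}=1$, then $D(a)^{p^e}=0$, so $\ad(\bar a)$ is nilpotent.

By Proposition \ref{Ppi} and Theorem Z, the subalgebra generated by $P_1/P_2$ is nilpotent. By Lazard's criterion this implies that $P$ is $p$-adic analytic (see \cite{DDMS} and the proof of \cite[Theorem 1.2]{Z2}). So $P$ has an open torsion-free subgroup $U$. The subgroup $\Gamma\cap U$ is trivial and dense in $U$, whence $U=1$.
\end{proof}

\section{Heights}

We begin with an \textbf{overview} of the proof of Theorem \ref{T3}. We show, by induction on the length of $w$, that $w(x)$ is unlikely to take a given point of a $G$-set to another given point if $G$ induces a group of large height on their orbit. As in \cite{Ab,FLP}, we follow the prefixes of $w$ and modify one variable.

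Multiplying this variable by a random element of a normal subgroup halves the probability, unless the prefixes $u_i$ produce a coincidence of points or a linear relation $v\sum\pm u_i(x)=0$ in a module. The sum here is a Fox derivative of $w$. Coincidences are unlikely by induction. Section \ref{S5} deduces that linear relations are unlikely too.

A finite group is \underline{quasinilpotent} if its quotient by the hypercenter is a direct product of nonabelian simple groups. Equivalently, it is the central product of a nilpotent group and its components (subnormal quasisimple subgroups). This class is closed under quotients, normal subgroups, subdirect products and central extensions; see \cite[X.13]{HB}.

Put $R_0=G$, and let $R_{j+1}$ be the smallest normal subgroup of $R_j$ with quasinilpotent quotient. The subgroups $R_j=R_j(G)$ are characteristic, and are preserved by epimorphisms. The \underline{generalized Fitting height} $h(G)$ is the least $j$ with $R_j=1$. Closure under central extensions gives
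\begin{equation}\label{comm}
[R_{j+1},R_j]=R_{j+1}.
\end{equation}

The \underline{height} $\hgt(\alpha)$ of a point of a $G$-set is the least $j$ such that $R_j$ fixes $\alpha$. It is constant on orbits. A permutation group of degree $d$ has height at most $d!$, so
\begin{equation}\label{block}
\text{if $R_j$ stabilizes a set $B\ni\alpha$ with $|B|\leq d$, then }\hgt(\alpha)\leq j+d!.
\end{equation}

Fix $\kappa\geq60$. Until the end of the proof of Proposition \ref{Pdisp}, \emph{$G$ denotes a finite group whose nonabelian composition factors have order at most $\kappa$}. Since Schur multipliers are finite, components of $G$ have order at most some $\kappa_1=\kappa_1(\kappa)$. Let $h=h(G)$ and let $S$ be a component of $R_{h-1}$. A noncentral element of $S$ has height $h$ under conjugation. So \eqref{block} shows that, as a point of the $G$-set of components, $S$ satisfies
\begin{equation}\label{comp}
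\hgt(S)\geq h-\kappa_1!.
\end{equation}

For $u\in\Fr_k$ put
\[\rho_u(t)=\sup\PP(\alpha\, u(x)=\alpha'),\]
where the supremum is over all $G$, all $G$-sets, and all points $\alpha,\alpha'$ with $\hgt(\alpha)\geq t$. This function is nonincreasing. We call $u$ \underline{dispersive} if $\rho_u(t)\to0$ as $t\to\infty$.

If $g$ is uniform in $G$ and independent of $x$, then $u(x)^g=u(x^g)$ is distributed as $u(x)$. It follows that conjugate words have the same distribution, and hence the same function $\rho$.

We need four lemmas. The first is the usual box lemma (compare Erd\H{o}s \cite{E}).

\begin{lemma}\label{Lbox}
Let $E$ have density $\geq\eps$ in a finite abelian group. Let $b_{ij}$, $1\leq i\leq r$, $1\leq j\leq n$, be independent uniform elements. With probability $\geq\eps^{n^r}$, all products $b_{1j_1}\cdots b_{rj_r}$ lie in $E$.
\end{lemma}

\begin{proof}
Start from $\PP(b_1\cdots b_r\in E)\geq\eps$, and replace the variables one at a time by $n$ independent copies. By Jensen's inequality, each new probability is at least the $n$th power of the previous one.
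\end{proof}

\begin{lemma}\label{Lsub}
Let a finite group $Z$ act linearly on a vector space. Let $U,U'$ be subspaces of dimension $\leq d$ such that $U\cap U'z\neq0$ for at least $\eta|Z|$ elements $z$, where $\eta>0$. Then the orbit of some nonzero $v\in U$ spans a space of dimension bounded in terms of $d$ and $\eta$.
\end{lemma}

\begin{proof}
We use induction on $\dim U$. We may assume that no proper subspace $U_0$ of $U$ satisfies the hypothesis with $\eta/2$. Then, for every such $U_0$, we have $U\cap U'z\not\subseteq U_0$ with probability $\geq\eta/2$. So for independent uniform $z_1,\dots,z_d$ we have $U\subseteq\sum U'z_j$ with probability at least $\eta_1=(\eta/2)^d$.

Fix $0\neq v\in U$ and take a further uniform $z$. Then $vz\in\sum U'z_jz$ with probability $\geq\eta_1$, and the tuple $(z_jz)_j$ is independent of $z$. So there is a fixed subspace $U''$ of dimension $\leq d^2$ with $\PP(vz\in U'')\geq\eta_1$.

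Let $vy_1,\dots,vy_N$ be linearly independent, where $y_i\in Z$. For each $z$, at most $d^2$ of the vectors $vy_iz$ lie in $U''$. Averaging over $z$ gives $N\eta_1\leq d^2$.
\end{proof}

In the next lemma a finite group $X$ acts linearly on a vector space, a normal subgroup $Y$ acts by scalars, and $W=X/Y$ is abelian. Thus $W$ permutes the subspaces. For a line $\ell$ and a subgroup $Z\leq W$, put $\ell[Z]=\sum_{z\in Z}\ell z$.

\begin{lemma}\label{Lline}
Let $\sigma_1,\dots,\sigma_r$ be endomorphisms of $W$, and let $U_1,\dots,U_r$ be subspaces of dimension $\leq d$. Suppose that a line $\ell$ lies in $\sum_iU_i\sigma_i(a)$ for at least $\eps|W|$ elements $a\in W$, where $\eps>0$. Then there are an index $i$ and a line $\ell'$, contained in a sum of at most $C$ translates of $\ell$, such that $\dim\ell'[\sigma_i(W)]\leq C$. Here $C$ depends only on $r,d,\eps$.
\end{lemma}

\begin{proof}
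Apply Lemma \ref{Lbox} with $n=rd+1$, and put $z_{ij}=\sigma_i(b_{ij})^{-1}$. With probability $\geq\eps^{n^r}$ we have, for all $j_1,\dots,j_r$,
\[\ell z_{1j_1}\cdots z_{rj_r}\subseteq\sum_iU_i\prod_{l\neq i}\sigma_i(b_{lj_l})z_{lj_l}.\]
The $i$th summand does not depend on $j_i$. So these $n^r$ lines span a space of dimension at most $rdn^{r-1}<n^r$.

Put $V_0=\ell$ and $V_i=\sum_jV_{i-1}z_{ij}$. In the event above, one of these sums is not direct. Hence for some fixed $i,j$ we have
\[V_{i-1}z_{ij}\cap\sum_{l<j}V_{i-1}z_{il}\neq0\]
with probability at least $\eta=\eps^{n^r}/(rn)$. Fix all variables other than $z_{ij}$ so that the conditional probability is still $\geq\eta$. Since $z_{ij}^{-1}$ is uniform in $\sigma_i(W)$, Lemma \ref{Lsub} applies to $U=V_{i-1}$ and the preimage of $\sigma_i(W)$ in $X$. It gives the required line in $V_{i-1}$.
\end{proof}

For a central product $X$ of quasisimple groups $S_\omega$, $\omega\in\Delta$, and for $J\subseteq\Delta$, write $X_J=\prod_{\omega\in J}S_\omega$.

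\begin{lemma}\label{Lpartner}
Let $H\leq X$, $\Sigma=\{\omega\mid S_\omega\not\leq H\}$ and $m\geq1$. There are disjoint sets $D\subseteq\Sigma$ and $D^*\subseteq\Delta$ with
\[|D^*|\leq|D|=\min(m,\lceil|\Sigma|/3\rceil)\]
such that, for each $\omega\in D$, the projection of $H\cap X_{\Delta\setminus D^*}$ to $S_\omega/Z(S_\omega)$ is not surjective.
\end{lemma}

\begin{proof}
Say that $J$ carries $\omega$ if $H\cap X_J$ projects onto $S_\omega/Z(S_\omega)$. If $J$ and $J'$ carry $\omega$, then so does $J\cap J'$, because $[X_J,X_{J'}]\leq X_{J\cap J'}$. Thus, if $\omega\in\Sigma$ is carried by any set, it is carried by a smallest one. This set is not $\{\omega\}$, since $S_\omega$ is perfect and does not lie in $H$. Choose in it a point $\omega^*\neq\omega$.

The graph on $\Sigma$ with edges $\{\omega,\omega^*\}$ has at most one cycle in each connected component, so it is $3$-colorable. Take $D$ inside a largest color class, and let $D^*$ consist of those $\omega^*$, $\omega\in D$, that are defined.
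\end{proof}

\section{Linear relations}\label{S5}

Fix words $u_0=1,u_1,\dots,u_r$ such that $u_iu_j^{-1}$ is dispersive whenever $i\neq j$. Write $g_i=u_i(x)$. There is a function $\theta(t)\to0$ such that, in every $G$-set,
\begin{equation}\label{coin}
\PP(\alpha g_i=\alpha' g_j)\leq\theta(t)\qquad\text{if }i\neq j\text{ and }\hgt(\alpha)\geq t.
\end{equation}

Let $K$ be an algebraically closed field of characteristic $p>0$, let $V$ be a finite dimensional $KG$-module, and let $0\neq v\in V$. For $c_0=1$ and $c_1,\dots,c_r\in K$ put
\[f(x)=\sum_{i=0}^rc_ig_i,\qquad q=\PP(vf(x)=0).\]
All bounds in this section, including those written $o(1)$, are uniform in $G$, $K$, $V$, $v$ and the $c_i$. They may depend on $\kappa$ and the $u_i$. If $r=0$ then $q=0$, so assume that $r\geq1$.

For a normal subgroup $X$ of $G$ let
\[E(x)=\{a\in X\mid vaf(x)=0\},\qquad\delta(x)=|E(x)|/|X|.\]
Since $f(axa^{-1})=af(x)a^{-1}$, the expectation of $\delta(x)$ is $q$. So, to prove that $q=o(1)$, it suffices to show for each fixed $\eps>0$ that either $q$ or $\PP(\delta(x)\geq\eps)$ is at most $o(1)$. We do this for three kinds of $X$.

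Characters of abelian groups take values in $K^\times$, and $G$ acts on them by $(\chi g)(b)=\chi(gbg^{-1})$. A \emph{weight of $v$} for an abelian $p'$-subgroup is a character in whose weight space $v$ has a nonzero component.

\begin{lemma}\label{Lab}
Let $X$ be an abelian normal $p'$-subgroup. If $v$ has a weight $\chi_0$ of height $\geq t$, then $q=o(1)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of characters of $X$ fixed by $R_{t-2}$. Characters outside $\Lambda$ have height $\geq t-1$. The coset $\chi_0\Lambda$ also has height $\geq t-1$. Otherwise $R_{t-2}$ would act trivially on $\Lambda$ and on $\langle\chi_0\rangle\Lambda/\Lambda$. It would then induce an abelian group on $\langle\chi_0\rangle\Lambda$, and $R_{t-1}$ would fix $\chi_0$.

Fix $\eps$ and an integer $m>4^r\eps^{-2^r}$. If $vf(x)=0$, then $\chi_0=\chi g_i$ for some $i\geq1$ and some weight $\chi$ of $v$. So if the weights of $v$ meet fewer than $m$ cosets of $\Lambda$, then \eqref{coin}, applied to the cosets, gives $q\leq mr\theta(t-1)$.

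Otherwise choose weights $\chi_1,\dots,\chi_m$ in distinct cosets. Outside an event of probability $\leq m^2r\theta(t-1)$, no $g_i$ with $i\geq1$ fixes any $\chi_j\chi_l^{-1}$ with $j\neq l$. Fix such an $x$. For each $i\geq1$ the characters
\[\psi_{ij}(b)=\chi_j(b^{g_i}b^{-1}),\qquad1\leq j\leq m,\]
are then distinct. We claim that $\delta(x)<\eps$.

Suppose not, and let $b_1,\dots,b_r$ be independent and uniform in $X$. By Lemma \ref{Lbox} with $n=2$, with probability $\geq\eps^{2^r}$ there is $a\in X$ such that $a\prod_{l\in I}b_l\in E(x)$ for all $I\subseteq\{1,\dots,r\}$. That is,
\[\sum_ic_i\,vag_i\prod_{l\in I}b_l^{g_i}=0.\]
Multiply by $\prod_{l\notin I}(-b_l^{g_l})$ and sum over $I$. The $i$th summand becomes $c_ivag_i\prod_l(b_l^{g_i}-b_l^{g_l})$, which vanishes for $i\geq1$. Therefore $va\prod_l(b_l-b_l^{g_l})=0$. So for each $j$ there is an $l$ with $\psi_{lj}(b_l)=1$.

Identify the $|X|$th roots of unity in $K$ with the complex ones. We have shown that the complex function
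\[\Psi(b_1,\dots,b_r)=\frac1m\sum_{j=1}^m\prod_{l=1}^r\big(1-\psi_{lj}(b_l)\big)\]
vanishes with probability $\geq\eps^{2^r}$. On the other hand, $\Psi-1$ is a signed sum of $2^r-1$ averages, each of $m$ distinct characters of $X^r$. Hence $\PP(\Psi=0)\leq\|\Psi-1\|_2^2\leq4^r/m$, contrary to the choice of $m$.
\end{proof}

In the next proof we compare the relations given by two independent tuples, in the spirit of the concatenation arguments of Tao and Ziegler \cite{TZ}.

\begin{lemma}\label{Ltwo}
Let $Y\leq X$ be normal $p'$-subgroups of $G$ with $[X,X]\leq Y\leq Z(X)$. Suppose that all nontrivial characters of $W=X/Y$ have height $\geq t$, and that $v$ has a $Y$-weight $\zeta$ that is nontrivial on $[X,X]$. Then $q=o(1)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
If $\hgt(\zeta)\geq t/2$, apply Lemma \ref{Lab} to $Y$. So assume that $j_0=\hgt(\zeta)<t/2$.

The formula $\beta(z,z')=\zeta([z,z'])$ defines a nontrivial alternating bicharacter of $W$. Let $W_0$ be its radical and $d=|W:W_0|$. Since $R_{j_0}$ fixes $\zeta$, it stabilizes the set of the $d$ characters $\beta(z,\cdot)$. By \eqref{block} we have $d!\geq t/2$, so $1/d=o(1)$.

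For $i\geq1$ put $\sigma_i(z)=z^{g_i}z^{-1}$ and $Z_i=\sigma_i(W)$. Define $\sigma_i'$ and $Z_i'$ in the same way from an independent copy $x'$ of $x$. We have $\beta(z,Z_i)=1$ if and only if $g_i$ fixes $\beta(z,\cdot)$. For fixed $z\notin W_0$ this has probability $\leq\theta(t)$.

The proportion of $Z_i$ lying in $W_0$ equals the proportion of $z\in W$ with $\beta(z,Z_i)=1$, since both are $|Z_iW_0:W_0|^{-1}$. So its expectation is at most $1/d+\theta(t)$. Let $\tau_{ij}$ be the proportion of $z\in Z_i$ with $\beta(z,Z_j')=1$. Since $x'$ is independent of $x$, we obtain
\begin{equation}\label{tau}
\mathbf E\,\tau_{ij}\leq1/d+2\theta(t)=o(1).
\end{equation}

Now suppose that $\delta(x)\geq\eps$ and $\delta(x')\geq\eps$. The projection of $V$ onto the weight space $V_\zeta$ commutes with $X$. Let $v_i$ be the projection of $vg_i$, and let $\ell=Kv_0$; this line does not depend on $x$. For $a\in E(x)$ we have $\sum c_iv_ia^{g_i}=0$. Thus
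\[\ell\subseteq\sum_{i\geq1}(Kv_i)\sigma_i(a)\]
for at least $\eps|W|$ elements $a\in W$. Lemma \ref{Lline} gives an index $i$ and a line $\ell'$, lying in a sum of at most $C_1$ translates of $\ell$, with $\dim\ell'[Z_i]\leq C_1$.

Translate the corresponding inclusion for $x'$ by the same elements of $W$ and add. We get $\ell'\subseteq\sum_jU_j\sigma'_j(a)$ for at least $\eps|W|$ elements $a$, with $\dim U_j\leq C_1$. Lemma \ref{Lline} now gives an index $j$ and a line $\ell''$, lying in a sum of at most $C_2$ translates of $\ell'$, with $\dim\ell''[Z'_j]\leq C_2$. Since $W$ is abelian, $\dim\ell''[Z_i]\leq C_1C_2$. Hence, for $Z=Z_iZ'_j$, the space $M=\ell''[Z]$ has dimension at most $C=C_1C_2^2$. This constant depends only on $r$ and $\eps$.

The preimage of $Z$ in $X$ acts on $M$, and by conjugation on $\End M$. An operator representing $z\in Z$ is an eigenvector for the latter action, with character $\beta(z,\cdot)|_Z$. So at most $C^2$ such characters occur, and therefore $\tau_{ij}\geq C^{-2}$. By \eqref{tau},
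\[\PP(\delta(x)\geq\eps)^2\leq C^2\sum_{i,j}\mathbf E\,\tau_{ij}=o(1).\qedhere\]
\end{proof}

The third case uses the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK}. It states that, for a finite set $B$, for $\eps>0$ and for all sufficiently large $m$, every subset of $B^m$ of density $\geq\eps$ contains a \emph{combinatorial line}. This is a set obtained by fixing the coordinates outside a nonempty set $J$ and giving all coordinates in $J$ a common value, which runs over $B$.

\begin{lemma}\label{Lcomp}
If a component $S$ of $G$ moves $v$ and $\hgt(S)\geq t$, then $q=o(1)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $X$ be the product of the conjugates $S_\omega$, $\omega\in\Delta$, of $S$, where $S_{\omega g}=S_\omega^g$. Let $H$ be the stabilizer of $v$ in $X$. The set $\Sigma=\{\omega\mid S_\omega\not\leq H\}$ is nonempty. Fix $\eps$, and choose $m$ as in the density Hales--Jewett theorem for all alphabets of size $\leq\kappa_1^{r+1}$.

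If $vf(x)=0$, then $\Sigma\subseteq\bigcup_{i\geq1}\Sigma g_i$. So if $|\Sigma|<3m$, then $q\leq3mr\theta(t)$.

Otherwise take $D,D^*$ from Lemma \ref{Lpartner}, with $|D|=m$. Outside an event of probability $\leq m^2(r+1)^2\theta(t)$, the sets $Dg_0,\dots,Dg_r$ are pairwise disjoint. Fix such an $x$. We claim that $\delta(x)<\eps$.

Suppose not. Choose isomorphisms $\iota_\omega:S\to S_\omega$ and consider the homomorphism
\[\pi:(S^{r+1})^D\to X,\qquad(s_{\omega i})\mapsto\prod_{\omega,i}\iota_\omega(s_{\omega i})^{g_i}.\]
By averaging, there is $a_0\in X$ such that $\pi^{-1}(a_0^{-1}E(x))$ has density $\geq\eps$. This set contains a combinatorial line, with variable set $J\subseteq D$. Put $\iota(s)=\prod_{\omega\in J}\iota_\omega(s)$. Then there is $a\in X$ such that
\[a\,\iota(s_0)^{g_0}\cdots\iota(s_r)^{g_r}\in E(x)\qquad\text{for all }s_0,\dots,s_r\in S.\]
Let $S^{r+1}$ act on $V$ through the homomorphism $(s_i)\mapsto\prod\iota(s_i)^{g_i}$. The submodule $M$ generated by $va$ satisfies $Mf(x)=0$.

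The subgroup $a\,\iota(S)a^{-1}$ lies in $X_J\leq X_{\Delta\setminus D^*}$ and projects onto $S_\omega/Z(S_\omega)$ for $\omega\in J$. So it does not lie in $H$. Thus the zeroth factor of $S^{r+1}$ acts nontrivially on $M$. Being perfect, it acts nontrivially on some composition factor. This factor has the form $M_0\otimes\dots\otimes M_r$, where the $M_i$ are irreducible $KS$-modules and $M_0$ is nontrivial.

Choose a noncentral $p'$-element $s\in S$ and put $b_i=\iota(s)^{g_i}$. The $b_i$ commute. For $y\in M$ and $j\geq0$ we have
\[0=yb_0^jf(x)=\sum_ic_i\,yg_ib_i^j.\]
Multiply on the right by the coefficient of $T^j$ in the polynomial $\prod_{l=1}^r(T-b_l)$ and sum over $j$. This gives $M\prod_{l=1}^r(b_0-b_l)=0$.

On a nontrivial irreducible $KS$-module only central elements act as scalars, so $s$ has at least two eigenvalues there. Hence we can choose an eigenvalue $\xi_0\neq1$ of $s$ on $M_0$, and an eigenvalue $\xi_l\neq\xi_0$ on each $M_l$, $l\geq1$. Then $\prod_l(b_0-b_l)$ has the nonzero eigenvalue $\prod_l(\xi_0-\xi_l)$ on $M_0\otimes\dots\otimes M_r$, a contradiction.
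\end{proof}

\begin{proposition}\label{Plin}
Let $h=h(G)\geq2$. If $R_{h-1}$ fixes no nonzero vector of $V$, then $q=o(1)$ as $h\to\infty$.
\end{proposition}

\begin{proof}
Put $R=R_{h-1}$ and $T=R_{h-2}$. We may assume that $v$ generates $V$. If a component of $R$ acts nontrivially on $V$, then one of its conjugates moves $v$. In this case apply Lemma \ref{Lcomp} and \eqref{comp}.

Otherwise $R$ induces a nilpotent group on $V$. The $p'$-part of this group fixes no nonzero vector, since the $p$-part would then fix one of those vectors. By Maschke's theorem the same holds on an irreducible quotient of $V$. Replace $V$ by this quotient, $v$ by its nonzero image, and $G$ by its image in $GL(V)$. This does not decrease $q$, and it preserves $h$. Now $V$ is faithful and irreducible, so $R$ is a nontrivial nilpotent $p'$-group.

By \eqref{comm}, some chief factor $X/Y$ of $G$ with $X\leq R$ is not centralized by $T$. Choose one with $|X|$ minimal. Then $T$ centralizes all chief factors of $G$ below $Y$. So $T/C_T(Y)$ is nilpotent, and $R$ centralizes $Y$. Therefore $[X,X]\leq Y\leq Z(X)$. Since $[X/Y,T]=X/Y$, all nontrivial characters of $X/Y$ have height $\geq h-1$.

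By Clifford's theorem, the weights on $V$ of an abelian normal subgroup form one orbit, and their kernels intersect trivially. If $X$ is abelian, it follows from $[X,T]\neq1$ that $T$ fixes no weight of $X$, and Lemma \ref{Lab} applies. If $X$ is nonabelian, every weight of $Y$ is nontrivial on $[X,X]$, and Lemma \ref{Ltwo} applies.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S6}

\begin{proposition}\label{Pdisp}
Every word $1\neq w\in\Fr_k$ is dispersive.
\end{proposition}

\begin{proof}
We use induction on the length of $w$. We may assume that $w$ is cyclically reduced and, after renaming or inverting variables, that it begins with $x_1$.

Number the occurrences $x_1^{c_i}$, $c_i=\pm1$, of this variable from left to right by $i=0,\dots,r$. Let $u_i$ be the prefix of $w$ preceding the occurrence if $c_i=1$, and the prefix ending with it if $c_i=-1$. The $u_i$ are distinct proper prefixes, $u_0=1$ and $c_0=1$. For $i\neq j$ the word $u_iu_j^{-1}$ is conjugate to $u_j^{-1}u_i$, which is nontrivial and shorter than $w$. So Section \ref{S5} applies to these words. With $g_i=u_i(x)$ we have
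\[w(bx_1,x_2,\dots,x_k)=\varphi_x(b)\,w(x),\qquad\varphi_x(b)=\prod_{i=0}^rg_ib^{c_i}g_i^{-1}.\]

Fix $m\geq1$ and put $C=(\kappa^{3m})!$. We will show that, for a point $\alpha$ of height $h$,
\begin{equation}\label{rec}
\PP(\alpha w(x)=\alpha')\leq\max\big(2^{-m},\tfrac12\rho_w(h-C)\big)+o(1)
\end{equation}
uniformly as $h\to\infty$. Then the limit $\rho_\infty$ of $\rho_w$ satisfies $\rho_\infty\leq\max(2^{-m},\rho_\infty/2)$ for all $m$, and so it is zero.

The event in \eqref{rec} is empty or has the form $w(x)\in Hg$, where $H$ is the stabilizer of $\alpha$. Enlarge $H$ to a subgroup that is maximal subject to not containing $R_{h-1}$, and factor out its core. This does not decrease the probability. Now $H$ is core-free, $h(G)=h$, and $R=R_{h-1}$ lies in $HM$ for every nontrivial normal subgroup $M$ of $G$.

Put $d=|R:H\cap R|\geq2$. Applying \eqref{block} to the $d$ cosets of $H$ in $HR$, we get
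\begin{equation}\label{up}
\PP(w(x)\in HRg)\leq\rho_w(h-d!).
\end{equation}
If $b$ is a random element of $R$ independent of $x$, then
\[\PP(w(x)\in Hg)=\PP(\varphi_x(b)w(x)\in Hg).\]
For fixed $x$ let $B(x)=\{b\in R\mid\varphi_x(b)w(x)\in Hg\}$. This set is empty unless $w(x)\in HRg$. Moreover,
\begin{equation}\label{coset}
\varphi_x(b)\varphi_x(b')^{-1}\in H\cap R\qquad\text{for }b,b'\in B(x).
\end{equation}

\underline{Case 1.} Suppose that $Z(R)\neq1$. Let $M\leq Z(R)$ be a minimal normal subgroup of $G$, of exponent $p$. Since $R=(H\cap R)M$, the normal subgroup $[R,R]R^p$ lies in $H$. So $R$ is an elementary abelian $p$-group, and $\varphi_x$ is an endomorphism of $R$.

Exactly $d$ elements $\chi\in\Hom(R,\Fp)$ vanish on $H\cap R$. By \eqref{coset}, the density of $B(x)$ in $R$ is at most $|\varphi_x(R):\varphi_x(R)\cap H|^{-1}$. This is the proportion of those $d$ elements for which
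\[\chi\circ\varphi_x=\chi\sum_ic_ig_i=0.\]
The group $G/R$ has height $h-1$. By \eqref{comm}, $R_{h-2}/R$ fixes no nonzero vector of $\Hom(R,\Fp)\otimes\overline{\mathbb F}_p$. So, by Proposition \ref{Plin}, the displayed equality has probability $o(1)$ for each $\chi\neq0$. Taking $b$ uniform in $R$ and using \eqref{up}, we obtain
\[\PP(w(x)\in Hg)\leq d^{-1}\rho_w(h-d!)+o(1).\]
Either $d\geq2^m$ or $d!\leq C$, so \eqref{rec} follows.

\underline{Case 2.} Suppose that $Z(R)=1$. Then $R$ is a direct product of nonabelian simple groups $S_\omega$, $\omega\in\Delta$. Apply Lemma \ref{Lpartner} to $X=R$ and its subgroup $H\cap R$. We have $|D|\geq1$ and $d\leq\kappa^{|\Sigma|}$.

By \eqref{comp} and \eqref{coin}, with probability $1-o(1)$ all the sets $Dg_i^{-1}$, $i\geq1$, avoid $D\cup D^*$. For such an $x$ and for $b\in X_D$, the element $\varphi_x(b)$ lies in $X_{\Delta\setminus D^*}$ and has the same $D$-coordinates as $b$. By \eqref{coset} and Lemma \ref{Lpartner}, for each $\omega\in D$ the $\omega$-coordinates of the elements of $B(x)\cap X_D$ lie in one coset of a proper subgroup of $S_\omega$. Taking $b$ uniform in $X_D$, we obtain
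\[\PP(w(x)\in Hg)\leq2^{-|D|}\rho_w(h-d!)+o(1).\]
If $|\Sigma|\geq3m$, then $|D|=m$. Otherwise $d!\leq C$. Again \eqref{rec} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Larsen and Shalev proved that if $\PP(w(x)=g)\geq\eps$ in a finite group $G$, then the nonabelian composition factors of $G$ have order at most some $\kappa=\kappa(w,\eps)$; see \cite[Theorem 5.2]{LS2} and \cite[Section 1]{BS}. Use this $\kappa$. In the regular action every point has height $h(G)$, so $\rho_w(h(G))\geq\eps$. By Proposition \ref{Pdisp} this bounds $h(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Case (b) is contained in Corollary \ref{Cp}. In case (a), let $\Gamma$ be the dense torsion subgroup and let $\eps=\PP(w(x)=g)>0$. The corresponding probability in any continuous quotient of $G$ is at least $\eps$. By Theorem \ref{T3} and its proof, there are $h$ and $\kappa$ such that every finite continuous quotient of $G$ has height $\leq h$ and nonabelian composition factors of order $\leq\kappa$.

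Let $N$ be an open normal subgroup of $G$. We construct an open normal subgroup $N^*$ of $G$, contained in $N$, that has trivial image in every finite quasinilpotent continuous quotient of $N$.

Let $M$ be the intersection of the open normal subgroups of $N$ of index $\leq\kappa$. It is normal in $G$, and it is open because $N$ is topologically finitely generated. In a quasinilpotent quotient of $N$ the image of $M$ lies in the hypercenter, so this image is nilpotent.

For a prime $p$ let $M/M_p$ be the maximal pro-$p$ quotient of $M$. By Corollary \ref{Cp}, the group $G/M_p$ is finite. The dense subgroup $\Gamma\cap M$ of $M$ is generated by finitely many elements of finite order, and $M_p=M$ unless $p$ divides one of these orders. Hence $N^*=\bigcap_pM_p$ is open and has the required property.

Put $N_0=G$ and $N_{j+1}=N_j^*$. Let $\bar G$ be a finite continuous quotient of $G$. If the image of $N_j$ lies in $R_j(\bar G)$, then its image in $R_j(\bar G)/R_{j+1}(\bar G)$ is a normal subgroup, and hence quasinilpotent. So the image of $N_{j+1}$ lies in $R_{j+1}(\bar G)$. By induction, $N_h$ has trivial image in every $\bar G$. Thus the open subgroup $N_h$ is trivial, and $G$ is finite.
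\end{proof}

\end{document}
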